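\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ill-posedness of low regularity NLW]{Ill-posedness of low regularity semilinear wave equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider semilinear wave equations with a nonlinearity of power $p$ and data in $H^\gamma\times H^{\gamma-1}$, in dimensions $n\geq 4$. For small $\gamma$ there is a range of exponents, permitted by the classical scaling and concentration examples, in which Tao conjectured local well-posedness. We disprove this conjecture. In particular, well-posedness in $L^2\times H^{-1}$ holds for all nonlinearities of power $p$ if and only if $p\leq 1+\frac3n$. For the scalar pure power equations, focusing or defocusing, we obtain norm inflation on all but a proportion $O(1/n)$ of the conjectured range. On the whole range we show that Lipschitz dependence on the data fails for a suitable system. The counterexamples are built from interfering beams of very high frequency, whose nonlinear evolution we control by iterating in an exotic Strichartz space.
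\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{nlw}
\left\{\begin{aligned}
\Box u:=u_{tt}-\Delta u&=F(u)\\
(u,u_t)(0)&=(u_0,u_1)\in\HH^\gamma:=H^\gamma(\R^n)\times H^{\gamma-1}(\R^n)
\end{aligned}\right.
\end{equation}
in dimensions $n\geq4$ and at regularities $0\leq\gamma<\frac12$. These restrictions on $n$ and $\gamma$ are in force throughout. The unknown $u$ may be scalar or vector valued, and the nonlinearity is of power $p>1$ in the sense that
\begin{equation}\label{F}
F(0)=0,\qquad |F(u)-F(v)|\lesssim|u-v|\bigl(|u|^{p-1}+|v|^{p-1}\bigr).
\end{equation}
The model cases are the real scalar equations with
\begin{equation}\label{model}
F(u)=\pm|u|^p\qquad\text{or}\qquad F(u)=\pm|u|^{p-1}u.
\end{equation}
Following \cite{tao}, we call \eqref{nlw} \emph{locally well-posed} in $\HH^\gamma$ if every datum gives rise, for some positive time, to a weak solution in $C^0_tH^\gamma_x$ that is unique in some auxiliary space and depends continuously on the datum. By a \emph{finite energy solution} we mean a weak solution in $C^0_tH^1_x\cap C^1_tL^2_x$.

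The problem of finding the pairs $(\gamma,p)$ for which well-posedness holds for every $F$ obeying \eqref{F} was studied by Kapitanski, \cite{kap}, Lindblad, \cite{lind}, Lindblad and Sogge, \cite{ls}, Keel and Tao, \cite{kt}, and Tao, \cite{tao}. A summary is given in \cite[Proposition 1.1]{tao}. Solutions that concentrate along a light ray show that it is necessary to have
\begin{equation}\label{pC}
p\leq p_C(\gamma):=1+\frac{4}{n+1-4\gamma},
\end{equation}
a condition which for $\gamma<\frac12$ is stronger than the one imposed by scaling. When $\gamma\geq\frac{n-3}{2(n-1)}$, it is also sufficient. At lower regularities the best known result involves a second exponent,
$$
p_T(\gamma):=1+\frac{3+2\gamma}{n-4\gamma}.
$$

\begin{theorem}[Known well-posedness, \cite{kap}, \cite{ls}, \cite{tao}]\label{known}
Let $0\leq\gamma<\frac{n-3}{2(n-1)}$ and $p\leq\min\{p_C(\gamma),p_T(\gamma)\}$, and exclude the point at which $p=p_C(\gamma)=p_T(\gamma)$. Then \eqref{nlw} is locally well-posed in $\HH^\gamma$ for every $F$ obeying \eqref{F}.
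\end{theorem}

This leaves open the region
$$
D:=\bigl\{(\gamma,p):\ p_T(\gamma)<p\leq p_C(\gamma)\bigr\},
$$
which meets every regularity $0\leq\gamma<\frac18(n+3-\sqrt{n^2-2n+33})$. In the introduction of \cite{tao}, Tao conjectured that well-posedness holds throughout $D$, except perhaps at the corner $(0,p_C(0))$. We know of no later result, positive or negative, inside this region.

To see why the conjecture is plausible, recall the argument for $\gamma=0$. On a unit time interval, the dual Strichartz estimates give
\begin{equation}\label{standard}
\|\Box^{-1}G\|_{L^\infty_tL^2_x}\lesssim\|G\|_{L^2_tL^b_x},\qquad \tfrac{2n}{n+3}\leq b\leq2 .
\end{equation}
As $F$ is locally Lipschitz from $L^2_x$ to $L^{2/p}_x$, an iteration in $C^0_tL^2_x$ closes when $p\leq1+\frac3n=p_T(0)$. This looks wasteful, since it uses nothing about $u$ except its $L^2_x$ norm. Indeed, it is observed in \cite{tao} that if the equation is projected to one dyadic frequency band, then well-posedness holds all the way to $p_C$. The only difficulty is thus the influence of very high frequencies of $u$ on lower frequencies of $F(u)$. Tao remarked that norms which measure only size and shape seem unable to pass $p_T$, and suggested exploiting the regularity of $u$ along null directions.

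Our purpose is to show that this interaction is a true obstruction, so that the conjecture is false. Two further exponents appear:
$$
p_1(\gamma):=1+\frac{3+4\gamma}{n-6\gamma},\qquad
p_2(\gamma):=1+\frac{3+2\gamma}{n-\frac12-4\gamma}.
$$
Note that $p_1(0)=p_T(0)=1+\frac3n$. Our main result concerns the model equations.

\begin{theorem}[Norm inflation]\label{main}
Let $F$ be one of the nonlinearities \eqref{model}, with $p\leq p_C(\gamma)$. Assume one of the following:
\begin{itemize}
\item[(i)] $p>1+\frac{3+4\gamma}{n-8\gamma}$;
\item[(ii)] $p>p_1(\gamma)$ and $n\geq6$;
\item[(iii)] $p>p_2(\gamma)$ and $(n-4)\gamma\geq\frac34$.
\end{itemize}
Then for all $0<T\leq1$ and $\eps>0$ there are real data $u_0,u_1\in C^\infty_c(\R^n)$ such that \eqref{nlw} has a unique finite energy solution $u$ on $[0,1]\times\R^n$ and
$$
\|(u_0,u_1)\|_{\HH^\gamma}\leq\eps,\qquad \sup_{0\leq t\leq T}\|u(t)\|_{H^\gamma}\geq\eps^{-1}.
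$$
\end{theorem}

The proof is in Section~\ref{inflation-sec}. The theorem says that the solution map, defined on smooth data, has no continuous extension to any neighborhood of the origin in $\HH^\gamma$, even for the defocusing equation. In every dimension $n\geq4$ it covers the whole edge $\gamma=0$ of $D$ and an open part of $D$ next to that edge. For large $n$ the region $D$ has area comparable to $n^{-1}$, while the part not covered by (ii) and (iii) is a strip of width $O(n^{-2})$ along the curve $p=p_T(\gamma)$.

For systems, which the conjecture includes, the side conditions are unnecessary and there may be no solution at all, whatever auxiliary space is used.

\begin{theorem}[Non-existence]\label{nonexistence}
Let $p>\min\{p_1(\gamma),p_2(\gamma)\}$, $p\neq2$. There are data in $\HH^\gamma$, of arbitrarily small norm, for which the system
\begin{equation}\label{system}
\Box u^1=0,\qquad \Box u^2=|u^1|^p
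\end{equation}
has no weak solution in $L^\infty_tH^\gamma_x([0,T]\times\R^n)$ for any $T>0$.
\end{theorem}

Together with Theorem~\ref{known}, and with \eqref{pC} for $p=2$, this shows that the simple argument based on \eqref{standard} was optimal.

\begin{corollary}[The threshold in $L^2$]
The problem \eqref{nlw} is locally well-posed in $L^2\times H^{-1}$ for every $F$ obeying \eqref{F} if and only if $p\leq1+\frac3n$.
\end{corollary}

Our last result applies to all of $D$.

\begin{theorem}[Failure of Lipschitz dependence]\label{lipschitz}
Let $p>p_T(\gamma)$. There is a vector valued $F$ obeying \eqref{F} with the following property. All data in $C^\infty_c$ give unique global weak solutions, but for each $T>0$ the map from these data to $u\in C^0_tH^\gamma_x([0,T]\times\R^n)$ fails to be Lipschitz on every neighborhood of the origin in $\HH^\gamma$.
\end{theorem}

This is proved in Section~\ref{lip-sec}. Theorem~\ref{known} therefore cannot be extended to any point of $D$ by a method that yields Lipschitz dependence, such as the contraction argument of \cite{tao}. We do not decide whether well-posedness with merely continuous dependence holds in the remaining strip $p_T<p\leq\min\{p_1,p_2\}$, where $\gamma>0$.

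Let us describe the mechanism. A free wave of frequency $M\gg N^2$ can stay in a tube of width $1/N$ around a light ray for unit time. We superpose several such beams, at angles of order $(N/M)^{1/2}$. They remain in the same tube if $M\gg N^3$. If the tube is widened to $N^{-1/2}$ in one direction, then $M\gg N^2$ suffices. These two options lead to $p_1$ and $p_2$. The interference pattern of the beams obeys a periodic Schr\"odinger equation and recurs with period comparable to $1/N$, as in the Talbot effect. The mean of $u^2$ over the pattern is constant in time, but the mean of $F(u)$ is not. Hence $F(u)$ contains a source which moves at the speed of light and pulsates at frequency $N$. Such a source saturates \eqref{standard}. The creation of a mean term from oscillations is known in nonlinear optics as rectification, see \cite{jmr}, and transfers from high to low frequencies are a familiar cause of ill-posedness, see \cite{bt}, \cite{cct}.

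For the scalar equation we must also show that the solution stays close to the beams, and this cannot be done in $\HH^\gamma$, where the problem is ill-posed. Here we borrow the main idea of Tao and Visan, \cite{tv}, which has a precursor in work of Nakanishi, \cite{nak}, and was applied to the wave equation in \cite{bclpz}. One iterates in an \emph{exotic} Strichartz space, with fewer derivatives and more time integrability, in which the nonlinearity is Lipschitz. The iteration rests on an inhomogeneous estimate that the admissible Strichartz estimates do not imply. In \cite{tv} this is used to prove stability; we use it to prove instability. Our space is $L^\infty_tL^r_x$ with $r$ slightly larger than $2$. It involves no derivatives, and so does not see the frequency $M$.

\subsection{Notation}

We write $X\lesssim Y$ for $X\leq CY$. The constant may depend on $n$, $p$, $\gamma$, $F$, $T$ and on auxiliary exponents and profiles, but not on the large parameter $N$. The symbol $o(1)$ refers to the limit $N\to\infty$. We abbreviate the $L^q_tL^r_x$ norm to $\|\cdot\|_{q,r}$; unless stated otherwise, the time interval is $[0,1]$. The Fourier transform is $\hat f(\zeta)=\int e^{-ix\cdot\zeta}f(x)\,dx$. A \emph{free wave} is a solution of $\Box w=0$, and
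$$
\Box^{-1}G(t):=\int_0^t\frac{\sin(s|\nabla|)}{|\nabla|}\,G(t-s)\,ds .
$$

Let $P_\lambda$ and $P_{\leq\lambda}$, $\lambda\in2^\Z$, be the usual smooth Littlewood--Paley projections. We use the dispersive estimate
\begin{equation}\label{disp}
\|e^{\pm it|\nabla|}P_\lambda f\|_\infty\lesssim\lambda^n(1+\lambda|t|)^{-\frac{n-1}2}\|f\|_1
\end{equation}
and the Strichartz estimates, including the endpoint, in their dual form.

\begin{lemma}[Strichartz estimates, \cite{kt}]\label{strichartz}
Let $\frac1{b_0}=\frac12+\beta_0$ with $0\leq\beta_0\leq\frac12$, and let $\frac1q=\min\{\frac{n-1}2\beta_0,\frac12\}$. Then
$$
\Bigl\|\int_\R e^{\pm is|\nabla|}P_\lambda G(s)\,ds\Bigr\|_2\lesssim\lambda^{n\beta_0-\frac1q}\|G\|_{L^{q'}_tL^{b_0}_x(\R\times\R^n)} .
$$
\end{lemma}

For $\beta_0>\frac1{n-1}$ this follows from the case $\beta_0=\frac1{n-1}$ and Bernstein's inequality.

\section{Local well-posedness in an exotic space}\label{exotic-sec}

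In this section we solve \eqref{nlw} for data whose free evolution is small in $L^\infty_tL^r_x$. We write
$$
\tfrac1r=\tfrac12-\rho,\qquad\tfrac1b=\tfrac12+\beta,
$$
and assume that
\begin{equation}\label{range}
0\leq\rho\leq\beta,\qquad\rho+\beta<\tfrac2{n+1},\qquad n\beta+2\rho<\tfrac32 .
\end{equation}
The following estimate is a local in time relative of those in \cite{foschi}, \cite{harmse}, \cite{oberlin}. We prove it by the interpolation method of \cite{kt} and \cite{foschi}.

\begin{lemma}[Exotic Strichartz estimate]\label{exotic}
Assume \eqref{range}. Let $0<T\leq1$, $G\in L^\infty_tL^b_x([0,T]\times\R^n)$, and $z=\Box^{-1}G$. Then $z\in C^0_tL^r_x$ and $(z,z_t)\in C^0_t\HH^0$, and on $[0,T]\times\R^n$ we have
\begin{equation}\label{exotic-est}
\|z\|_{\infty,r}\lesssim T^{2-n(\rho+\beta)}\|G\|_{\infty,b}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $T=1$. For $0\leq s\leq1$ the operator $|\nabla|^{-1}\sin(s|\nabla|)P_{\leq1}$ has a kernel that is bounded in the Schwartz class, so its contribution is controlled by Young's inequality.

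Fix $\lambda\geq2$. Split $[0,1]$ into $I=[0,\lambda^{-1}]$, for which we set $\tau=\lambda^{-1}$, and the dyadic intervals $I=[\tau,2\tau]$ with $\lambda^{-1}\leq\tau\leq\frac12$. Consider
$$
S_IH:=\int_Ie^{\pm is|\nabla|}P_\lambda H(s)\,ds .
$$
By \eqref{disp}, $S_I$ maps $L^1_tL^1_x$ to $L^\infty_x$ with norm $O(\lambda^n(\lambda\tau)^{-(n-1)/2})$. By Lemma~\ref{strichartz} with $\beta_0=(\beta-\rho)/(1-2\rho)$, it maps $L^{q'}_tL^{b_0}_x$ to $L^2_x$ with norm $O(\lambda^{n\beta_0-1/q})$. We interpolate these bounds with weights $2\rho$ and $1-2\rho$, and then apply H\"older's inequality on $I$. The result is
$$
\|S_IH\|_r\lesssim\tau\lambda^{n(\rho+\beta)}(\lambda\tau)^{-E}\|H\|_{\infty,b},
$$
where
$$
E=(n-1)\rho+\tfrac{1-2\rho}q=\min\bigl\{\tfrac{n-1}2(\rho+\beta),\ \tfrac12+(n-2)\rho\bigr\}.
$$
Now $\tau(\lambda\tau)^{-E}\leq\lambda^{-\min\{1,E\}}$ for $\lambda^{-1}\leq\tau\leq1$. Summing over $I$ and including the factor $|\nabla|^{-1}$, we get
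$$
\|P_\lambda z\|_{\infty,r}\lesssim\lambda^{n(\rho+\beta)-1-\min\{1,E\}}\log\lambda\,\|G\|_{\infty,b}.
$$
The exponent of $\lambda$ is the largest of
$$
n(\rho+\beta)-2,\qquad\tfrac{n+1}2(\rho+\beta)-1,\qquad n\beta+2\rho-\tfrac32,
$$
and all three are negative by \eqref{range}. Summing in $\lambda$ gives \eqref{exotic-est}. Each dyadic piece is continuous in time and the series converges uniformly, so $z\in C^0_tL^r_x$.

Finally, \eqref{range} remains true with $\rho$ replaced by $0$, and the argument applies equally to the propagator $\langle\nabla\rangle^{-1}\cos(s|\nabla|)$. This gives $(z,z_t)\in C^0_t\HH^0$.
\end{proof}

\begin{remark}
Combining \eqref{standard} with Sobolev embedding gives \eqref{exotic-est} only when $n(\rho+\beta)\leq\frac32$. Our application requires $n(\rho+\beta)>\frac32$; see \eqref{sigma} below.
\end{remark}

\begin{proposition}[Small solutions]\label{lwp}
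Let $F$ obey \eqref{F}. Assume \eqref{range}, $r=pb$, and $\rho\leq\frac1n$. There is $\eta_0>0$ with the following property. Let $w$ be a free wave whose data are smooth and supported in $|x|\leq1$, and suppose that $\|w\|_{\infty,r}\leq\eta\leq\eta_0$. Then \eqref{nlw} has a finite energy solution $u$ on $[0,1]\times\R^n$ with the same data as $w$. It is supported in $|x|\leq1+t$ and obeys
\begin{equation}\label{close}
\|F(u)-F(w)\|_{\infty,b}\lesssim\eta^{2p-1}.
\end{equation}
Moreover, finite energy solutions with given data, of any size, are unique.
\end{proposition}

\begin{proof}
Since $r=pb$, \eqref{F} and H\"older's inequality give
\begin{equation}\label{lip}
\|F(u)-F(v)\|_{\infty,b}\lesssim\bigl(\|u\|_{\infty,r}+\|v\|_{\infty,r}\bigr)^{p-1}\|u-v\|_{\infty,r}.
\end{equation}
By Lemma~\ref{exotic}, if $\eta_0$ is small then $u\mapsto w+\Box^{-1}F(u)$ is a contraction on the set of $u\in C^0_tL^r_x$ supported in $|x|\leq1+t$ with $\|u\|_{\infty,r}\leq2\eta$. Its fixed point satisfies $\|u-w\|_{\infty,r}\lesssim\eta^p$, and \eqref{close} follows from \eqref{lip}.

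Next, compare $u$ with its translate $u_h(t,x):=u(t,x+h)$. The same two estimates give $\|u_h-u\|_{\infty,r}\lesssim\|w_h-w\|_{\infty,r}\leq C(w)|h|$, and then $\|F(u_h)-F(u)\|_{\infty,b}\leq C(w)|h|$. Thus $\nabla F(u)\in L^\infty_tL^b_x$. Applying Lemma~\ref{exotic} to $F(u)$ and to $\nabla F(u)$, we conclude that $u$ is a finite energy solution.

For uniqueness, note that $H^1\subset L^r$ because $\rho\leq\frac1n$. Hence any two finite energy solutions are bounded in $L^r_x$. If they have the same data, then \eqref{exotic-est} and \eqref{lip} show that they agree on a short interval whose length depends only on these bounds. We then iterate.
\end{proof}

\section{Interfering beams}\label{beam-sec}

This section contains the linear constructions. Fix $0<T\leq1$ and $\omega\in\{\frac12,1\}$, and put $d:=n-1+\omega$. Write $x=(x_1,x_\perp)$ and $x_\perp=(x_2,x')$ with $x'\in\R^{n-2}$. For large $N$ we use the moving coordinates
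$$
Y=Y(t,x):=\bigl(N(x_1-t),\,N^\omega x_2,\,Nx'\bigr),
$$
and we regard functions of $(t,x)$ also as functions of $(t,Y)$. Thus $dx=N^{-d}\,dY$.

\subsection{Test waves}
We begin with the free waves that will detect the radiation.

\begin{lemma}\label{test}
For large $N$ there is a free wave $\phi=e^{-iNt}\Phi_N(t,Y)$, which is Schwartz in $x$ with Fourier support in $|\zeta|\sim N$, such that
\begin{align}
\|\phi(t)\|_{L^2_x}+N^{-1}\|\phi_t(t)\|_{L^2_x}&\lesssim N^{\frac{1-d}2},\label{phi2}\\
\|\Phi_N(t)\|_{L^q_Y}&\lesssim1\qquad\text{for }\tfrac{2(n-1)}{n-2}<q\leq\infty,\label{phiq}
\end{align}
uniformly in $t$. Moreover, $\Phi_N(t,Y)\to\ell(t)\Phi(Y)$ locally uniformly, where $\ell$ and $\Phi$ are bounded and continuous, $\ell>0$ on $[0,1]$, and $\Phi(0)=1$.
\end{lemma}

\begin{proof}
Let $\psi\in C^\infty_c(-1,1)$ be even and non-negative with $\int\psi=1$. For $\xi=(\xi_2,\xi')\in\R^{n-1}$ let $g(\xi):=\prod_{i=2}^n\psi(\xi_i)$. Given $s$ and $\xi$ in the supports of $\psi$ and $g$, define $\zeta=(\zeta_1,\zeta_\perp)$ by
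$$
\tau:=N+s,\qquad\zeta_\perp:=(N^\omega\xi_2,N\xi'),\qquad\zeta_1:=\frac{|\zeta_\perp|^2-\tau^2}{2\tau}.
$$
Then $|\zeta|=(|\zeta_\perp|^2+\tau^2)/(2\tau)\sim N$ and $|\zeta|-\zeta_1=\tau$. Set
$$
\phi(t,x):=\iint e^{i(x\cdot\zeta-t|\zeta|)}\psi(s)g(\xi)\,d\xi\,ds .
$$
The map $(s,\xi)\mapsto\zeta$ is injective, with Jacobian $N^{d-1}|\zeta|/\tau\sim N^{d-1}$. So \eqref{phi2} follows from Plancherel's theorem.

Since $x\cdot\zeta-t|\zeta|=(x_1-t)\zeta_1+x_\perp\cdot\zeta_\perp-t\tau$, we have
$$
\Phi_N(t,Y)=\int\psi(s)e^{-ist-\frac{i\tau}{2N}Y_1}\Bigl[\int e^{iY_\perp\cdot\xi+\frac{iN}{2\tau}Y_1(N^{2\omega-2}\xi_2^2+|\xi'|^2)}g(\xi)\,d\xi\Bigr]ds .
$$
The bracket is a product of $n-1$ solutions of the one-dimensional Schr\"odinger equation. For $q\geq2$ these obey
$$
\Bigl\|\int_\R e^{iy\xi+i\theta\xi^2}\psi(\xi)\,d\xi\Bigr\|_{L^q_y}\lesssim\langle\theta\rangle^{-(\frac12-\frac1q)}.
$$
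Discarding the decay of the factor in $Y_2$, we bound the $L^q_{Y_\perp}$ norm of the bracket by $\langle Y_1\rangle^{-(n-2)(1/2-1/q)}$. This lies in $L^q_{Y_1}$ when $q>\frac{2(n-1)}{n-2}$, so \eqref{phiq} follows from Minkowski's inequality. The last assertion follows by letting $N\to\infty$ in the formula for $\Phi_N$, with $\ell(t)=\int\psi(s)\cos(st)\,ds$.
\end{proof}

Fix a non-negative $\chi\in C^\infty_c(0,T)$, not identically zero, and define
$$
\Lambda_N(G):=N^d\iint\chi(t)\,G\,\overline\phi\,dx\,dt=\iint\chi(t)\,e^{iNt}G\,\overline{\Phi_N}\,dY\,dt .
$$
By \eqref{phiq} and H\"older's inequality,
\begin{equation}\label{upper}
|\Lambda_N(G)|\lesssim N^{\frac db}\|G\|_{\infty,b}\qquad\text{whenever }\ \tfrac12+\tfrac1{2(n-1)}<\tfrac1b\leq1 .
\end{equation}
Now suppose that $\Box u=G$, with $u$ compactly supported in $x$. Since $\phi$ is a free wave,
$$
N^{-d}\Lambda_N(G)=\iint u\,\bigl(\chi''\overline\phi+2\chi'\overline{\phi_t}\bigr)\,dx\,dt .
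$$
Using \eqref{phi2} and the Fourier support of $\phi$, we obtain the lower bound
\begin{equation}\label{lower}
\sup_{0\leq t\leq T}\|u(t)\|_{H^\gamma}\gtrsim N^{\gamma-\frac32-\frac d2}\,|\Lambda_N(G)| .
\end{equation}

We also fix a Schwartz function $a\geq0$ with $\hat a\in C^\infty_c$ and
\begin{equation}\label{a}
\int a(Y)^p\,\overline{\Phi(Y)}\,dY\neq0 .
\end{equation}
To find one, take any non-zero $a_0\geq0$ with $\hat a_0\in C^\infty_c$ and let $a=a_0(\cdot/\delta)$ with $\delta$ small. Then \eqref{a} holds because $\Phi$ is bounded and continuous and $\Phi(0)=1$.

\subsection{Beams}
Next we construct free waves with envelope $a(Y)$.

\begin{lemma}\label{beam}
Fix integers $j\geq1$ and $k$, and real numbers $\nu>0$ and $\mu>2$. If $k\neq0$, assume also that $\mu>1+2\omega$. Let
$$
M:=N^\mu,\qquad K:=(2MN/\nu)^{1/2}.
$$
There is a complex free wave $w_{jk}$, whose data are smooth, supported in $|x|\leq1$, and of norm $O(N^{\mu\gamma-d/2})$ in $\HH^\gamma$, such that
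\begin{equation}\label{beam-form}
w_{jk}=\exp\Bigl(i\Bigl[jM(x_1-t)+kKx_2-\frac{k^2}{j}\frac{Nt}{\nu}\Bigr]\Bigr)\,a_N(t,Y),
\end{equation}
where $a_N\to a$ in $L^\infty_tL^q_Y$ for every $1\leq q\leq\infty$.
\end{lemma}

\begin{proof}
Let $\zeta^0:=(jM,kK,0)$ and consider first
$$
\tilde w:=e^{-it|\nabla|}\bigl[e^{ix\cdot\zeta^0}a(Y(0,x))\bigr].
$$
Its Fourier support lies in $|\zeta|\sim M$, which gives the bound on the data. It has the form \eqref{beam-form}, where the Fourier transform of $a_N$ in $Y$ is $e^{-it\Theta(\xi)}\hat a(\xi)$ and
$$
\Theta(\xi):=|\zeta|-\zeta_1-\frac{k^2K^2}{2jM},\qquad\zeta:=\zeta^0+(N\xi_1,N^\omega\xi_2,N\xi').
$$
Note that $N\ll K\ll M$. For bounded $\xi$ we have
\begin{gather*}
|\zeta|-\zeta_1=\frac{|\zeta_\perp|^2}{2\zeta_1}+O\Bigl(\frac{K^4}{M^3}\Bigr),\qquad\zeta_1=jM+O(N),\\
|\zeta_\perp|^2=k^2K^2+O\bigl(|k|KN^\omega+N^2\bigr).
\end{gather*}
Since $K^2\sim MN$, it follows that
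$$
\Theta=O\bigl(|k|N^{\omega-\frac{\mu-1}2}+N^{2-\mu}\bigr)=o(1).
$$
The same computation is valid for the holomorphic extension of $\Theta$ to bounded subsets of $\C^n$. By Cauchy's estimates, all derivatives of $\Theta$ are also $o(1)$ on the support of $\hat a$. Hence $a_N(t)\to a$ in the Schwartz topology, uniformly for $0\leq t\leq1$.

To obtain $w_{jk}$, multiply the data of $\tilde w$ by a fixed smooth cutoff that is supported in $|x|\leq1$ and equals $1$ near the origin. Since $|Y(0,x)|\geq N^{1/2}|x|$, this changes the data by $O(N^{-m})$ in each Schwartz seminorm, for every $m$. The wave group is continuous on the Schwartz class, so the resulting change in the wave can be absorbed into $a_N$.
\end{proof}

\subsection{The interference pattern}
We now choose the amplitudes of the beams. Let $\T:=\R/2\pi\Z$. For $\theta\in\T^2$ and $s\in\R$, consider the finite sums
\begin{equation}\label{U}
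U(\theta,s)=2\operatorname{Re}\sum_{1\leq j\leq J}\ \sum_{|k|\leq J}c_{jk}\,e^{i(j\theta_1+k\theta_2-k^2s/j)} .
\end{equation}
They are periodic in $s$, with period $2\pi J!$.

\begin{lemma}\label{pattern}
Let $F$ be one of the nonlinearities \eqref{model}, with $p\neq2$. There are $U$ of the form \eqref{U} and a positive integer multiple $\nu$ of $1/J!$ such that the periodic function $F(U(\theta,s))e^{i\nu s}$ has non-zero mean.
\end{lemma}

\begin{proof}
It suffices to find $U$ for which the real periodic function $m(s):=\int_{\T^2}F(U(\theta,s))\,d\theta$ is not constant. Let $\partial_1^{-1}$ denote the primitive in $\theta_1$ with mean zero. Then $\partial_sU=-\partial_1^{-1}\partial_2^2U$, so that $m'(0)=-Q(U(\cdot,0))$, where
$$
Q(U_0):=\int_{\T^2}F'(U_0)\,\partial_1^{-1}\partial_2^2U_0\,d\theta .
$$
The functional $Q$ is continuous in the $C^2$ topology. By truncating a Fourier series, it is therefore enough to find a smooth real $U_0$, with mean zero in $\theta_1$, such that $Q(U_0)\neq0$.

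Choose a smooth even function $h$ on $\T$ with $\int h=0$ and $\int F(h)\neq0$. For instance, one can take a sufficiently narrow non-negative bump of mass one and subtract its mean: the negative part stays bounded, while $\int|h|^p$ is large. Let $H$ be the odd primitive of $h$. Set
$$
\varrho(\theta_2):=2+\cos\theta_2,\qquad U_0(\theta):=\varrho(\theta_2)\,h\bigl(\theta_1+\varrho(\theta_2)\bigr).
$$
Then $F'(U_0)=\varrho^{p-1}F'(h)$ and
$$
\partial_1^{-1}\partial_2^2U_0=\varrho''H+\bigl(2(\varrho')^2+\varrho\varrho''\bigr)h+\varrho(\varrho')^2h',
$$
with $H$, $h$, $h'$ evaluated at $\theta_1+\varrho$. We have $\int F'(h)H=\int F'(h)h'=0$ by parity, and $F'(h)h=pF(h)$. An integration by parts in $\theta_2$ now gives
$$
Q(U_0)=p\,(2-p)\int_\T F(h)\int_\T\varrho^{p-1}(\varrho')^2\neq0 . \qedhere
$$
\end{proof}

Combining these lemmas, we obtain the waves that drive the counterexamples.

\begin{proposition}[Radiating beams]\label{radiate}
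Let $F$ be one of the nonlinearities \eqref{model}, with $p\neq2$, and let $\mu>1+2\omega$. For large $N$ there is a real free wave $w_N$, whose data are smooth and supported in $|x|\leq1$, such that
\begin{align}
\|(w_N,\partial_tw_N)(0)\|_{\HH^\gamma}&\lesssim N^{\mu\gamma-\frac d2},\label{w-data}\\
\|w_N\|_{\infty,q}&\lesssim N^{-\frac dq}\qquad\text{for }1\leq q\leq\infty,\label{w-size}\\
|\Lambda_N(F(w_N))|&\gtrsim1 .\label{w-rad}
\end{align}
\end{proposition}

\begin{proof}
Take $U$ and $\nu$ from Lemma~\ref{pattern}, and let $w_N:=2\operatorname{Re}\sum c_{jk}w_{jk}$. Lemma~\ref{beam} gives \eqref{w-data} and \eqref{w-size}. It also gives
$$
w_N-a(Y)U_N\to0\ \text{ in }L^\infty_tL^p_Y,\qquad\text{where }U_N:=U\Bigl(\frac MNY_1,\frac K{N^\omega}Y_2,\frac{Nt}\nu\Bigr).
$$
By \eqref{F} and homogeneity, $F(w_N)-a^pF(U_N)\to0$ in $L^\infty_tL^1_Y$. Using Lemma~\ref{test} and dominated convergence, we deduce that
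$$
\Lambda_N(F(w_N))=\iint\chi(t)\ell(t)\,a(Y)^p\,\overline{\Phi(Y)}\ F(U_N)e^{iNt}\,dY\,dt+o(1).
$$
The three frequencies $M/N$, $K/N^\omega$, $N/\nu$ tend to infinity. Approximate $F(U(\theta,s))e^{i\nu s}$ uniformly by trigonometric polynomials and apply the Riemann--Lebesgue lemma. This shows that $F(U_N)e^{iNt}$ converges weak-$*$ in $L^\infty_{t,Y}$ to the mean value $c_0\neq0$ of Lemma~\ref{pattern}. Therefore
$$
\Lambda_N(F(w_N))\to c_0\int\chi\ell\,dt\int a^p\,\overline\Phi\,dY,
$$
which is non-zero by \eqref{a}.
\end{proof}

\section{Norm inflation}\label{inflation-sec}

Here we prove Theorems~\ref{main} and~\ref{nonexistence}. In both cases the data will be those of $Aw_N$, where
\begin{equation}\label{params}
A:=N^{\frac\sigma{p-1}},\qquad\delta_N:=AN^{\mu\gamma-\frac d2},\qquad R_N:=N^{\sigma-\frac32-(\mu-1)\gamma}
\end{equation}
for a suitable $\sigma>0$. By \eqref{w-data}, these data have norm $O(\delta_N)$. By \eqref{lower},
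\begin{equation}\label{ratio}
|\Lambda_N(\Box u)|\gtrsim A^p\quad\Longrightarrow\quad\sup_{0\leq t\leq T}\|u(t)\|_{H^\gamma}\gtrsim R_N\delta_N .
\end{equation}
We first check that there is a choice of exponents for which $\delta_N\to0$, $R_N\to\infty$, and Proposition~\ref{lwp} applies.

\begin{lemma}[Choice of exponents]\label{choice}
Under the hypotheses of Theorem~\ref{main} we have $p<2$. Moreover, there are $\omega\in\{\frac12,1\}$, $\mu>1+2\omega$, $\sigma$, and exponents $r=pb$ obeying \eqref{range}, such that $\rho<\frac1{n+1}<\beta$ and
\begin{equation}\label{sigma}
\tfrac32+(\mu-1)\gamma<\sigma<(p-1)\min\Bigl\{\frac dr,\ \frac d2-\mu\gamma\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\omega=1$ in cases (i) and (ii), and $\omega=\frac12$ in case (iii). Let
$$
\sigma_0:=\tfrac32+2\omega\gamma,\qquad L:=\max\Bigl\{(1+2\omega)\gamma,\ \frac{n\sigma_0-\frac32d}{n-2}\Bigr\}.
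$$
For $\omega=1$ we have $L=\max\{3\gamma,\frac{2n\gamma}{n-2}\}$, which is at most $4\gamma$ and equals $3\gamma$ if $n\geq6$. In case (iii) we have $L=2\gamma$. Thus in all three cases
\begin{equation}\label{hyp}
\sigma_0<(p-1)\bigl(\tfrac d2-L\bigr).
\end{equation}
Since $L\geq2\gamma$, $p\leq p_C(\gamma)$, and $d\leq n$, this implies
\begin{equation}\label{s0}
\sigma_0<\frac{2d-8\gamma}{n+1-4\gamma}\leq\frac{2d}{n+1}.
\end{equation}
In particular $\gamma\leq\sigma_0-\frac32<\frac{n-3}{2(n+1)}$, and so $p\leq p_C(\gamma)<2$.

The relation $r=pb$ means that $\rho+\beta=\kappa(\rho):=(p-1)(\frac12-\rho)$. The last two conditions in \eqref{range} then read
\begin{equation}\label{two}
\kappa(\rho)<\tfrac2{n+1},\qquad n\kappa(\rho)-(n-2)\rho<\tfrac32,
\end{equation}
and both left-hand sides decrease in $\rho$. Define $\rho_1$ by $\kappa(\rho_1)=\sigma_0/d$. By \eqref{hyp} we have $\rho_1>L/d\geq0$. Both inequalities in \eqref{two} hold at $\rho_1$: the first by \eqref{s0}, and the second by the definition of $L$. On the other hand, the second fails at $\rho=0$, because $n\kappa(0)>n\sigma_0/d\geq\frac32$. Hence there is $\rho_0\in(0,\rho_1)$ such that \eqref{two} holds exactly for $\rho>\rho_0$. At $\rho_0$, both inequalities hold in the non-strict sense and one of them is an equality.

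Let $\beta_0:=\kappa(\rho_0)-\rho_0$. We claim that $\rho_0<\frac1{n+1}<\beta_0$. If the first inequality is an equality, then $p\leq p_C(\gamma)$ gives
$$
\rho_0=\frac12-\frac2{(n+1)(p-1)}\leq\frac{2\gamma}{n+1}<\frac1{n+1},\qquad\beta_0=\frac2{n+1}-\rho_0>\frac1{n+1}.
$$
If the second is an equality, then $(n-2)\rho_0\leq\frac{2n}{n+1}-\frac32=\frac{n-3}{2(n+1)}$. So $\rho_0<\frac1{2(n+1)}$ and $n\beta_0=\frac32-2\rho_0>1$. This proves the claim.

Now take $\rho\in(\rho_0,\rho_1)$ close to $\rho_0$. Then \eqref{range} holds, $\rho<\frac1{n+1}<\beta$, and $(p-1)d/r=d\kappa(\rho)>\sigma_0$. In view of \eqref{hyp}, the interval for $\sigma$ in \eqref{sigma} is non-empty when $\mu=1+2\omega$. It therefore remains non-empty for slightly larger $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose the exponents as in Lemma~\ref{choice}, and let $w_N$ be given by Proposition~\ref{radiate}. By \eqref{sigma} we have $\delta_N\to0$ and $R_N\to\infty$. By \eqref{w-size} and \eqref{sigma},
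$$
\|Aw_N\|_{\infty,r}\leq\eta:=CAN^{-d/r}\to0 .
$$
For large $N$, Proposition~\ref{lwp} therefore provides a finite energy solution $u$ on $[0,1]\times\R^n$, supported in $|x|\leq2$, with the same data as $Aw_N$.

Since $\beta>\frac1{n+1}>\frac1{2(n-1)}$, we may use \eqref{upper}. Together with \eqref{close} and $r=pb$, it gives
$$
\bigl|\Lambda_N(F(u))-A^p\Lambda_N(F(w_N))\bigr|\lesssim N^{\frac db}\eta^{2p-1}\lesssim\eta^{p-1}A^p=o(A^p).
$$
By \eqref{w-rad} and \eqref{ratio}, there is a time $t_N\in[0,T]$ with $\|u(t_N)\|_{H^\gamma}\gtrsim R_N\delta_N$.

The $H^\gamma$ norm has thus grown by a large factor, although it may still be small. To finish, we add many copies of $u$. Let $m:=\lfloor c\,\eps^2\delta_N^{-2}\rfloor$, with $c>0$ a small constant, and set
$$
u^*(t,x):=\sum_{i=1}^mu(t,x-iBe_1).
$$
For $B>4$ the summands have disjoint supports. So $u^*$ is a finite energy solution with data in $C^\infty_c$, and it is unique by Proposition~\ref{lwp}. As $B\to\infty$, the inner products of distinct translates tend to zero in both $\HH^\gamma$ and $H^\gamma$. Hence for large $B$,
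$$
\|(u^*,u^*_t)(0)\|_{\HH^\gamma}\lesssim m^{1/2}\delta_N,\qquad\|u^*(t_N)\|_{H^\gamma}\gtrsim m^{1/2}R_N\delta_N .
$$
The first norm is at most $\eps$ if $c$ is small enough. The second is then $\gtrsim\eps R_N$, which exceeds $\eps^{-1}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonexistence}]
The hypothesis on $p$ says that for $\omega=1$ or $\omega=\frac12$,
$$
\tfrac32+(\mu-1)\gamma<(p-1)\bigl(\tfrac d2-\mu\gamma\bigr)
$$
holds at $\mu=1+2\omega$. Fix a slightly larger $\mu$ for which it still holds. Take $\sigma$ just below the right-hand side, so that $\delta_N\to0$ and $R_N\delta_N\to\infty$ in \eqref{params}. With $w_N$ given by Proposition~\ref{radiate} for $F(u)=|u|^p$, the pair
$$
\bigl(Aw_N,\ \Box^{-1}|Aw_N|^p\bigr)
$$
solves \eqref{system}. By \eqref{w-rad}, the implication \eqref{ratio} applies to its second component.

Since $T$ was arbitrary, we obtain for each $\eps>0$ and $j\geq1$ a solution $u^{(j)}$ of \eqref{system} on $[0,1]\times\R^n$, supported in $|x|\leq2$ and with smooth data, such that
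$$
\|(u^{(j)},u^{(j)}_t)(0)\|_{\HH^\gamma}\leq2^{-j}\eps,\qquad\sup_{0\leq t\leq1/j}\|u^{(j)}(t)\|_{H^\gamma}\geq j .
$$
The sum $u:=\sum_ju^{(j)}(t,x-10je_1)$ solves \eqref{system}, and its data have norm at most $\eps$. By uniqueness for the linear wave equation, applied first to $u^1$ and then to $u^2$, every weak solution with these data coincides with $u$ for $t\leq1$. Each summand is the product of $u$ with a translate of a fixed smooth cutoff, and these cutoffs are uniformly bounded multipliers on $H^\gamma$. Hence $u\notin L^\infty_tH^\gamma_x([0,T]\times\R^n)$ for every $T>0$.
\end{proof}

\section{Failure of Lipschitz dependence}\label{lip-sec}

We close with the proof of Theorem~\ref{lipschitz}. Interference forced us to raise the frequency $M$ or to widen the tube. If we only wish to amplify small differences, the pulsation can instead be supplied by the nonlinearity, and a single beam with $\omega=1$ and $M\gg N^2$ suffices.

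Let $u=(u^1,u^2,u^3,u^4)$ take values in $\C\times\C\times\R\times\C$. Let $\vartheta\in C^\infty_c(\R)$ equal $1$ on $[-1,1]$, and define
$$
h(z,s):=\vartheta(|z|)\,\vartheta(s)\,|z|^{1+is},\qquad(z,s)\in\C\times\R,
$$
with $h(0,s)=0$. This function is globally Lipschitz. Consequently,
$$
F(u):=\bigl(0,\ 0,\ 0,\ |(u^1,u^2,u^3)|^{p-1}\,h(u^2,u^3)\bigr)
$$
obeys \eqref{F}. The first three components of a solution are free waves, and the fourth solves a linear equation with a known source. So smooth compactly supported data give unique global weak solutions.

We may assume that $T\leq1$. Take $\omega=1$, so that $d=n$. Since $p>p_T(\gamma)$, we can choose $\mu>2$ and $\sigma$ with
$$
\tfrac32+(\mu-1)\gamma<\sigma<(p-1)\bigl(\tfrac n2-\mu\gamma\bigr).
$$
Then $A\to\infty$, $\delta_N\to0$, and $R_N\to\infty$ in \eqref{params}. Let $w:=w_{10}$ be the beam of Lemma~\ref{beam} with $j=1$ and $k=0$. It satisfies $|w|=|a_N|$ and is supported in $|x|\leq2$ for $0\leq t\leq1$. Let $v$ be the free wave with data $(0,\vartheta(|x|/3))$, so that $v=t$ on this set. For a small constant $\eta>0$, we compare the two solutions
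$$
\tilde u:=(Aw,\ 0,\ \eta v,\ 0),\qquad u:=(Aw,\ e^{-N/\eta}w,\ \eta v,\ \Box^{-1}G),
$$
where $G$ is the last component of $F(u)$. Their data have norm $O(\eta)+o(1)$ in $\HH^\gamma$, and the difference of their data has norm $O(e^{-N/\eta}N^{\mu\gamma-n/2})$.

For large $N$ the cutoffs in $h$ equal $1$ on the support of $w$, and there we have
$$
h(u^2,u^3)=e^{-N/\eta}e^{-iNt}|a_N|^{1+i\eta t},\qquad|(u^1,u^2,u^3)|=A|a_N|+O(1).
$$
Since $a_N\to a$ in $L^\infty_t(L^1_Y\cap L^\infty_Y)$, it follows that
$$
e^{N/\eta}A^{1-p}e^{iNt}G\to a^{p+i\eta t}\qquad\text{in }L^\infty_tL^1_Y .
$$
By Lemma~\ref{test},
$$
e^{N/\eta}A^{1-p}\Lambda_N(G)\to\iint\chi(t)\ell(t)\,a(Y)^{p+i\eta t}\,\overline{\Phi(Y)}\,dY\,dt .
$$
By \eqref{a} and dominated convergence, this limit is non-zero for all sufficiently small $\eta$. Fixing such an $\eta$ and using \eqref{lower}, we conclude that
$$
\sup_{0\leq t\leq T}\|u(t)-\tilde u(t)\|_{H^\gamma}\gtrsim e^{-N/\eta}A^{p-1}N^{\gamma-\frac32-\frac n2}=R_N\,e^{-N/\eta}N^{\mu\gamma-\frac n2}.
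$$
The ratio of the distance between the solutions to the distance between their data is thus $\gtrsim R_N\to\infty$. As $\eta$ can be taken arbitrarily small, Theorem~\ref{lipschitz} follows.
\hfill$\square$

\begin{thebibliography}{10}

\bibitem{bt}
I. Bejenaru, T. Tao, \emph{Sharp well-posedness and ill-posedness results for a quadratic non-linear Schr\"odinger equation}, J. Funct. Anal. \textbf{233} (2006), 228--259.

\bibitem{bclpz}
A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c, X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, Comm. Partial Differential Equations \textbf{38} (2013), 575--607.

\bibitem{cct}
M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{foschi}
D. Foschi, \emph{Inhomogeneous Strichartz estimates}, J. Hyperbolic Differ. Equ. \textbf{2} (2005), 1--24.

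\bibitem{harmse}
J. Harmse, \emph{On Lebesgue space estimates for the wave equation}, Indiana Univ. Math. J. \textbf{39} (1990), 229--248.

\bibitem{jmr}
J.-L. Joly, G. M\'etivier, J. Rauch, \emph{Diffractive nonlinear geometric optics with rectification}, Indiana Univ. Math. J. \textbf{47} (1998), 1167--1241.

\bibitem{kap}
L. Kapitanski, \emph{Weak and yet weaker solutions of semilinear wave equations}, Comm. Partial Differential Equations \textbf{19} (1994), 1629--1676.

\bibitem{kt}
M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{lind}
H. Lindblad, \emph{A sharp counterexample to the local existence of low-regularity solutions to nonlinear wave equations}, Duke Math. J. \textbf{72} (1993), 503--539.

\bibitem{ls}
H. Lindblad, C. D. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. \textbf{130} (1995), 357--426.

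\bibitem{nak}
K. Nakanishi, \emph{Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power}, Internat. Math. Res. Notices (1999), no. 1, 31--60.

\bibitem{oberlin}
D. M. Oberlin, \emph{Convolution estimates for some distributions with singularities on the light cone}, Duke Math. J. \textbf{59} (1989), 747--757.

\bibitem{tao}
T. Tao, \emph{Low regularity semi-linear wave equations}, Comm. Partial Differential Equations \textbf{24} (1999), 599--629; arXiv:math/9709222.

\bibitem{tv}
T. Tao, M. Visan, \emph{Stability of energy-critical nonlinear Schr\"odinger equations in high dimensions}, Electron. J. Differential Equations (2005), no. 118, 1--28.

\end{thebibliography}
\end{document}
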